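# Convergence of Euclidean Epstein–Glaser renormalization and the existence of perturbed conformal field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Epstein–Glaser series for a relevant perturbation of a two-dimensional unitary conformal field theory (CFT) converges to an entire function of the coupling. For every real coupling, its sum yields a Wightman theory in infinite volume whose short-distance limit is the CFT. Beyond the usual axioms we need one inequality. We prove it for every compact unitary CFT in the sense of Segal, and directly for compactified free bosons. In particular, the massless sine-Gordon model exists on the whole plane for every $\beta^2<8\pi$ and every coupling.

## 1. Introduction

Keller [Ke] showed that the Epstein–Glaser method [EG] works in Euclidean signature. The renormalized exponential $S(g)$ of an interaction $\int gO$ is built order by order from the condition
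$$S(g+h)=S(g)S(h)\qquad\text{if }\operatorname{supp}g\cap\operatorname{supp}h=\emptyset. \tag{1}$$
The result is a formal power series in a compactly supported $g$. To obtain a quantum field theory, one must sum the series, let $g$ become constant, and return to Minkowski space. We carry out all three steps for relevant perturbations of two-dimensional CFTs. Such perturbations have been a standard way to specify quantum field theories since [Z1].

**Previous results on convergence.** Constantinescu and Flume [CF] proved finite-volume convergence for perturbations of rational models of dimension $\Delta<1$, where no renormalization is needed. Al. Zamolodchikov [Z2] and Grinza and Magnoli [GrM] conjectured that the sphere partition function of a perturbed rational CFT is entire. Bahns and Rejzner [BR] proved convergence of the Lorentzian Epstein–Glaser series for sine-Gordon when $\Delta=\beta^2/4\pi<1$.

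**Previous results on sine-Gordon.** The full range $\beta^2<8\pi$ has been treated in finite volume [BGN, NRS, DH, Pe, BRV]. In infinite volume, the massless model was treated for $\beta^2<4\pi$ in [FP] and for $\beta^2=4\pi$ in [BW], and the massive model for $\beta^2<6\pi$ in [GuM]. The preprint [Bh] treats the marginal point $\beta^2=8\pi$. The infinite-volume construction for all $\beta^2<8\pi$ is listed as open in [Me, Vi]. I know of no earlier existence theorem for relevant perturbations of a general CFT.

**Method.** There are three main ingredients.

1. A generalization of Onsager's electrostatic inequality [On] gives the observables a submultiplicative norm.
2. In this norm, condition (1) turns finite-order estimates into convergence. The argument combines a polymer expansion, as in [BY], with the majorant method of Poincaré's linearization theorem.
3. Multiple reflections [GJ] on round spheres give a differential inequality for the free energy, and hence bounds uniform in the volume. Spheres are also used to obtain Euclidean invariance in [DDJ].

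## 2. Definitions and results

A *chart* is a Möbius map $\gamma$. Its *centre* is $\gamma(0)$ and its *disc* is $\gamma(\mathbb D)$, where $\mathbb D$ is the open unit disc.

The fields of a CFT form an orthogonal sum $V=\bigoplus_{\Delta\ge0}V_\Delta$ of finite-dimensional unitary representations $U_\alpha$ of the circle. We require $V_0=\mathbb C\Omega$ and $\sum q^\Delta\dim V_\Delta<\infty$ for some $q\in(0,1)$. The letter $e$ runs over a homogeneous orthonormal basis.

A *monomial* is a commutative product $m=v_1[\gamma_1]\cdots v_n[\gamma_n]$ with $v_i\in V_{\Delta_i}$ and distinct centres. Its correlator $\langle m\rangle$ is multilinear in the $v_i$ and continuous in the $\gamma_i$, and $\langle1\rangle=1$. We assume the usual axioms.

* **(A1)** Correlators are invariant under $\gamma_i\mapsto\gamma\gamma_i$. Factors $\Omega[\gamma]$ may be omitted, and $v[\gamma\circ re^{i\alpha}]=r^\Delta(U_\alpha v)[\gamma]$.
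* **(A2)** Each $V_\Delta$ has an antiunitary involution $*$. An anti-Möbius map $\theta$ acts antilinearly by $\theta(v[\gamma])=v^*[z\mapsto\theta\gamma(\bar z)]$, and $\langle\theta m\rangle=\overline{\langle m\rangle}$.
* **(A3)** Put $e^\dagger[\gamma]=e^*[z\mapsto\gamma(1/z)]$. Then $\langle e^\dagger[\gamma]v[\gamma]\rangle=(e,v)$. If the centres of $m$ lie in $\gamma(\mathbb D)$ and those of $m'$ lie outside its closure, the operator product expansion (OPE) converges absolutely:
$$\langle m'm\rangle=\sum_e\langle m'e[\gamma]\rangle\langle e^\dagger[\gamma]m\rangle .$$

These axioms imply reflection positivity. If $\theta$ is the reflection in $\gamma(\partial\mathbb D)$ and $F$ is a linear combination of monomials centred in $\gamma(\mathbb D)$, then $\langle\theta F\cdot F\rangle=\sum_e|\langle e^\dagger[\gamma]F\rangle|^2\ge0$.

We call the CFT **stable** if there is $\kappa\ge1$ such that, for all $n$,
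$$|\langle v_1[\gamma_1]\cdots v_n[\gamma_n]\rangle|\le\prod_i\kappa^{\Delta_i}\|v_i\|\quad\text{whenever the discs are disjoint.}\tag{S}$$

For $100\le R\le\infty$, let $\Sigma_R$ be the sphere with metric $|dz|/(1+|z|^2/4R^2)$. Thus $\Sigma_\infty$ is the plane. Let $\gamma_x$ be a chart with centre $x$, derivative of length one at $0$, and $\gamma_x(\infty)$ antipodal to $x$. In the plane take $\gamma_x(z)=x+z$. Write $v(x)=v[\gamma_x]$.

Fix finitely many linearly independent real scalar primary fields $O_a=O_a^*$ of dimensions $0<\Delta_a<2$. Put $y_a=2-\Delta_a$ and $y=\min y_a$. A *coupling* is a tuple $g=(g^a)$ of smooth, compactly supported complex functions on $\Sigma_R$. Reflections act by $\theta g=\bar g\circ\theta$. Section 3 defines a Banach space $\mathcal A(U)$ of observables for each open set $U$.

**Theorem A (convergence).** *In a stable CFT there are symmetric multilinear maps $E_n$, covariant under the isometries of $\Sigma_R$, with $E_0=1$ and $E_1(g)=\sum_a\int g^aO_a$, such that*
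$$S(g)=\sum_n E_n(g^{\otimes n})/n!$$
*converges in $\mathcal A(U)$ for every $g$ and every open $U\supset\operatorname{supp}g$. The sum satisfies (1). It is a limit of lattice regularizations with local counterterms of order at most $2/y$. The function $z\mapsto S(zg)$ is entire of order at most $2/y$.*

Put $Z_R(g)=\langle S(g)\rangle$ and $f_t^a(x)=t^{-y_a}f^a(x/t)$.

**Theorem B (the quantum field theory).** *Let the CFT be stable and let $\lambda=(\lambda^a)$ be any real constant coupling.*

*(a) We have $e^{-CR^2}\le Z_R(\lambda)\le e^{CR^2}$.*

*(b) Every sequence $R\to\infty$ has a subsequence along which $Z_R(\lambda+f)/Z_R(\lambda)$ converges for all couplings $f$ on $\mathbb R^2$. The derivatives $W_n$ of the limit at $f=0$ are symmetric, Euclidean invariant and reflection positive, and*
$$|W_n(f_1,\dots,f_n)|\le C^n(n!)^{13}\prod_i\sup_x(1+|x|)^3\sum_{k\le2}|\nabla^kf_i(x)|.\tag{2}$$
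*They are the Schwinger functions of a theory satisfying all Wightman axioms except possibly uniqueness of the vacuum.*

*(c) If the $f_i$ have disjoint supports, then $W_n((f_1)_t,\dots,(f_n)_t)\to\langle\prod_iE_1(f_i)\rangle$ as $t\to0$.*

*(d) Suppose that $\lambda\ne0$ and that the CFT has a stress tensor. Let $O$ be the part of $\sum\lambda^aO_a$ of highest dimension. At non-coincident points, the three-point function of $O$ differs from that of $O+c$ in the CFT, for every constant $c$. In particular, the theory is not scale invariant.*

**Theorem C (stability).** *Every compact unitary CFT in the sense of Segal is stable. So is every lattice theory of free bosons.*

Both classes are defined in Section 8.

**Corollary.** *For every $0<\beta^2<8\pi$ and every $\lambda\in\mathbb R$, the massless sine-Gordon model with interaction $\lambda\int{:}\cos\beta\phi{:}$ has all the properties in Theorems A and B.*

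To obtain the corollary, take the free boson with charges in $\beta\mathbb Z$. Charges in $(\beta/k)\mathbb Z$ allow fractional vertex operators as further fields $O_a$. The counterterms (7) for this interaction are even in $\phi$, have charge in $\beta\mathbb Z$, and have dimension less than $\beta^2/4\pi$. They are therefore multiples of the identity.

We do not prove a mass gap or uniqueness of the infinite-volume limit. For other specific CFTs, such as the minimal models, Theorem C takes Segal's axioms as its hypothesis. We do not verify those axioms here.

## 3. Norms on observables

Let $U$ be open. Consider formal sums $F=\sum c_km_k$, where each monomial $m_k$ has unit vectors and disjoint discs contained in $U$. Give them the norm $\sum|c_k|\kappa^{\Delta(m_k)}$, where $\Delta(m)$ is the total dimension.

If $m'$ has its centres outside $\overline U$, then $F\mapsto\langle m'F\rangle$ is a bounded functional: shrink the charts of $m'$ and apply (S). Let $\mathcal A(U)$ be the quotient of this weighted $\ell^1$ space by the common kernel of these functionals. Denote its norm by $\|\cdot\|_U$. These spaces form a prefactorization algebra in the sense of [CG], with the following properties.

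**(N1)** An inclusion $U\subset U'$ induces a contraction, and $|\langle F\rangle|\le\|F\|_U$. Möbius and anti-Möbius maps act isometrically.

**(N2)** For disjoint $U_i$, the product is well defined and
$$\Big\|\prod F_i\Big\|_{\bigcup U_i}\le\prod\|F_i\|_{U_i}.$$

Both follow directly from the definition. Next, for $r,\ell\le R$, (A1) and (S) give
$$\|e(x)\|_{B(x,\ell)}\le(\kappa/\ell)^{\Delta_e},\qquad|\langle e^\dagger(x)F\rangle|\le(2\kappa r)^{\Delta_e}\|F\|_{B(x,r)}.\tag{3}$$
By (A3), there is therefore $L_0\ge1$ such that $F=\sum_e\langle e^\dagger(x)F\rangle e(x)$ in $\mathcal A(B(x,\ell))$ whenever $\ell\ge L_0r$. Let $P_x^sF$ be the part of this sum with $\Delta_e\le s$. Then
$$\|(1-P^s_x)F\|_{B(x,\ell)}\le C_s(r/\ell)^{\Delta}\|F\|_{B(x,r)},\tag{4}$$
where $\Delta$ is the least dimension exceeding $s$. Expanding about a fixed nearby point also shows that $e[\gamma]$ is norm continuous in $\gamma$.

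We write $X^\ell$ for the open $\ell$-neighbourhood of a set $X$. For small $\eta>0$ put
$$|g|_\ell=\sum_a\sum_{k\le2}\ell^{\,y_a-\eta+k}\|\nabla^kg^a\|_\infty .$$
For $\ell'\le\ell$ we have
$$(\ell'/\ell)^4|g|_\ell\le|g|_{\ell'}\le(\ell'/\ell)^{y-\eta}|g|_\ell.\tag{5}$$

For components $a_1,\dots,a_n$, let $\sigma=2-\sum y_{a_i}$ be the degree of divergence. We take $\eta<y/4$ so small that
$$\Delta+k>\sigma\quad\Longrightarrow\quad\Delta+k-\sigma>n\eta$$
for every dimension $\Delta$ and every $k\in\{0,1,2\}$. This is automatic for $n>4/y$, so only finitely many $n$ matter. Constants may depend on $\eta$, but the objects we construct do not.

## 4. Renormalization at finite order

### The regularization

Let $\varepsilon\le1$ be a power of two. A *grid* is an $\varepsilon$-separated set $\Lambda\subset\Sigma_R$ together with a partition of $\Sigma_R$ into cells, one for each $x\in\Lambda$. The cell of $x$ lies in $B(x,3\varepsilon)$ and has area $w_x$. For every reflection there is a symmetric grid with no point on the mirror.

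Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. On $\Sigma_R^n$ put $\Phi_r=\prod_{i<j}\chi(d(x_i,x_j)/r)$. For dyadic $r\in(\varepsilon,1]$ put $\varphi_r=\Phi_r-\Phi_{r/2}$, and put $\varphi_\varepsilon=\Phi_\varepsilon$. Define
$$\xi_{r,x}=\prod_i\chi\Big(\frac{d(x,x_i)}{10r}\Big),\qquad\varphi_{r,x}=\frac{\varphi_r\,\xi_{r,x}}{\sum_{x'\in\Lambda}w_{x'}\xi_{r,x'}}.$$
The denominator is at least $cr^2$ on $\operatorname{supp}\varphi_r$. Thus $\sum_xw_x\varphi_{r,x}=\varphi_r$, the function $\varphi_{r,x}$ is supported in $\overline B(x,20r)^n$, and $|\nabla^k\varphi_{r,x}|\le C_{n,k}r^{-2-k}$.

The regularized exponential is
$$S^\varepsilon(g)=\prod_{x\in\Lambda}\Big(1+\sum_{n\ge1}\frac{J_{x,n}(g^{\otimes n})}{n!}\Big)=\sum_n\frac{E_n^\varepsilon(g^{\otimes n})}{n!}.\tag{6}$$
Here $J_{x,1}(g)=w_x\sum_a g^a(x)O_a(x)$, and the higher $J_{x,n}$ are defined recursively. The map $\widetilde E_n=E_n^\varepsilon-\sum_xJ_{x,n}$ involves only lower orders. For fixed components $a_1,\dots,a_n$ it is a distribution on $\Sigma_R^n$.

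For a test function $G$, let $G_x^0$ and $G_x^1$ be its constant and linear Taylor terms at $(x,\dots,x)$ in the chart $\gamma_x$. Let $G_x^2=G-G_x^0-G_x^1$. Set
$$F^k_{r,x}=\widetilde E_n(\varphi_{r,x}G_x^k),\qquad J_{x,n}(G)=-w_x\sum_{\varepsilon\le r\le1}\ \sum_{k=0,1}P_x^{\sigma-k}F^k_{r,x}.\tag{7}$$

Thus $J_{x,n}(G)$ is a field at $x$ that depends only on the 1-jet of $G$ at $(x,\dots,x)$. It vanishes for $n>2/y$. Consequently $S^\varepsilon$ satisfies (1) exactly. It is covariant when an isometry acts on both $g$ and the grid.

**Proposition 1.** *Let $L\ge1$ and $\varepsilon/L\le\ell\le1$. Suppose each $g_i$ is supported in a ball of radius $L\ell$, and let $X=\bigcup\operatorname{supp}g_i$. Then, uniformly in $R$, $\varepsilon$ and the grid,*
$$\|E_n^\varepsilon(g_1\otimes\dots\otimes g_n)\|_{X^\ell}\le C_{n,L}\prod|g_i|_\ell.\tag{8}$$
*As $\varepsilon\to0$, these observables converge in each $\mathcal A(X^\ell)$ to a limit $E_n$ independent of the grids. As $R\to\infty$, the limit converges to its planar version.*

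**Proof.** We prove (8) by induction on $n$, together with
$$\|J_{x,n}(g_1\otimes\dots\otimes g_n)\|_{B(x,\varepsilon/L)}\le C_{n,L}\prod|g_i|_\varepsilon.\tag{9}$$
For $n=1$ both follow from (3), and the convergence is that of Riemann sums. Let $n\ge2$.

*Step 1: away from the diagonal.* Let $\varepsilon/L\le r\le1$. Let the $h_i$ be supported in balls of radius $Lr$, and put $Y=\bigcup\operatorname{supp}h_i$. Let $\psi$ satisfy $|\nabla^k\psi|\le C_kr^{-k}$. Assume either that $\psi=0$ where $\operatorname{diam}\{x_i\}\le r/L$, or that $r\le L\varepsilon$. We claim that
$$\|\widetilde E_n(\psi\cdot h_1\otimes\dots\otimes h_n)\|_{Y^r}\le C\prod|h_i|_r.\tag{10}$$

Cut each $h_i$ into boundedly many pieces supported in balls of radius $r'=r/(100nL)$. On each product of these balls, expand $\psi$ in a rapidly convergent Fourier series in local coordinates. This reduces the claim to product test functions.

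In the first case, the centres of the balls in a nonzero term have diameter at least $r/L-2r'$. They therefore split into two groups at distance greater than $10r'$. No $J_{x,n}$ contributes, and by (1) the term is a product of two lower-order $E^\varepsilon$. Apply (N2) and the induction hypothesis at scale $r'$.

In the second case, (6) gives boundedly many products of lower-order $J$ at distinct sites. Apply (N2) and (9). This proves (10).

*Step 2: summing over scales.* Let $G=\bigotimes g_i$, where each $g_i$ has a single component and $|g_i|_\ell\le1$. Split each $g_i$ into its constant term, linear term and remainder at $x$, and cut these off outside $B(x,21r)$. Then (10) gives
$$\|F^k_{r,x}\|_{B(x,25r)}\le Cr^{-2}(r/\ell)^{2-\sigma-n\eta+k}.\tag{11}$$
This holds for all $r$ if $k\le1$, and for $r\le\ell$ if $k=2$.

Let $r_0$ be the largest dyadic number with $25L_0r_0\le\ell/2$. If $r_0<\varepsilon$, interpret $\Phi_{r_0}$ as $0$. Since $P^{\sigma-2}_x=0$, we have
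$$E_n^\varepsilon(G)=\widetilde E_n\big((1-\Phi_{r_0})G\big)+\sum_{r\le r_0}\sum_xw_x\sum_{k\le2}(1-P_x^{\sigma-k})F^k_{r,x}-\sum_{r>r_0}\sum_xw_x\sum_{k\le1}P_x^{\sigma-k}F^k_{r,x}.\tag{12}$$

The first term is bounded by (10).

In the second term, the sum over $k$ vanishes unless $x$ is within $20r$ of $\operatorname{supp}g_1$. These $x$ have total weight at most $C\ell^2$ and satisfy $B(x,\ell/2)\subset X^\ell$. By (4) and (11), scale $r$ contributes terms of size
$$C(r/\ell)^{\Delta+k-\sigma-n\eta}\tag{13}$$
with $\Delta+k>\sigma$. The exponent is positive, so the sum over $r\le r_0$ is bounded.

In the third term only $x\in\operatorname{supp}g_1$ contribute. By (3) and (11) we again obtain (13), now with $\Delta+k\le\sigma$. The exponent is negative, so the sum over $r>r_0$ is bounded.

This proves (8). The last estimate, taken at a single site with $\ell=\varepsilon$, proves (9).

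*Step 3: limits.* Fix $\ell$ and $r$. As $\varepsilon\to0$, the functions $\varphi_{r,x}$ converge in $C^\infty$, uniformly in $x$, with the sum in their denominator becoming an integral. By Step 1 and induction, $F^k_{r,x}$ converges, locally uniformly in $x$, to a continuous function of $x$. Hence each Riemann sum in (12) converges. The bound (13) dominates the sum over $r$. The limit is
$$E_n(G)=E_n\big((1-\Phi_1)G\big)+\sum_{r\le1}\int\Big[E_n(\varphi_{r,x}G)-\sum_{k\le1}P_x^{\sigma-k}E_n(\varphi_{r,x}G_x^k)\Big]dx.\tag{14}$$
On the right, $E_n$ is evaluated only away from the diagonal, where the lower orders determine it. So the limit is independent of the grids, and is therefore covariant.

As $R\to\infty$, the metric, charts and cutoffs converge smoothly on compact sets. The same dominated convergence argument applies. ∎

## 5. Convergence of the series

Write $S^\varepsilon_n(g)=E_n^\varepsilon(g^{\otimes n})/n!$ and define
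$$c_n=\sup\|S_n^\varepsilon(g)\|_{(\operatorname{supp}g)^\ell}.$$
The supremum runs over all $R$, all grids, all $\varepsilon\le\ell\le1$, and all $g$ with $|g|_\ell\le1$ that are supported in a union of $n$ balls of radius $\ell$. Proposition 1 and a partition of unity show that $c_n<\infty$. We need no information on the growth of the constants in that proposition.

**Proposition 2.** *There is $M$ such that $c_n\le M^n$ for all $n$.*

**Proof.** Let $g$ be any coupling and let $\varepsilon\le\ell\le1$. Take a partition of unity $(\chi_b)$ indexed by a maximal $\ell/2$-separated set, with $\operatorname{supp}\chi_b\subset B(b,\ell)$ and $|\nabla^k\chi_b|\le C\ell^{-k}$ for $k\le2$. Call $b$ and $b'$ adjacent if $d(b,b')<4\ell$. This graph has bounded degree.

Keep only the indices with $\chi_bg\ne0$, and let $p$ be their number. For a set $Y$ of these indices put
$$g_Y=\sum_{b\in Y}\chi_bg,\qquad K(Y)=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}S^\varepsilon(g_{Y'}).$$
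Then $S^\varepsilon(g)=\sum_YK(Y)$. By (1), $K(Y)$ factorizes over the connected components of $Y$.

The terms of $K(Y)$ are those containing every $\chi_bg$ with $b\in Y$. So its part $K_m(Y)$ of order $m$ vanishes if $m<|Y|$. If $m\ge|Y|$, the definition of $c_m$ gives
$$\|K_m(Y)\|\le2^mc_m(C|g|_\ell)^m$$
on the $\ell$-neighbourhood of $\bigcup_{b\in Y}\operatorname{supp}(\chi_bg)$. These neighbourhoods are disjoint for different components. There are at most $pC^m$ connected sets with at most $m$ elements. By (N2),
$$\sum_n\|S_n^\varepsilon(g)\|_{(\operatorname{supp}g)^\ell}\,z^n\ \ll\ \exp\Big(p\sum_{m\ge1}c_m(C_1|g|_\ell\,z)^m\Big).\tag{15}$$
Here $\ll$ means coefficientwise inequality, and $C_1$ is a geometric constant.

Choose $L\ge1$ with $eC_1L^{-y/2}\le1/2$. Let $g$ and $\ell$ be as in the definition of $c_n$.

If $\ell\le L\varepsilon$, the product (6) has at most $CL^2n$ nontrivial factors. By (9), each has bounded norm on $B(x,\varepsilon/2)$, also after replacing $g$ by $zg$ with $|z|=1$. Hence $\|S_n^\varepsilon(g)\|\le C_L^n$.

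If $\ell>L\varepsilon$, apply (15) at scale $\ell/L$. There $|g|_{\ell/L}\le L^{-y/2}$ by (5), and $p\le Dn$ with $D=CL^2$. Since $n^k/k!\le e^n$, the two cases together give
$$c_n\le C_L^n+2^{-n}\sum_{k\ge1}D^k\sum_{\substack{n_1+\dots+n_k=n\\ n_i\ge1}}c_{n_1}\cdots c_{n_k}.$$

The term $k=1$ is $2^{-n}Dc_n$. Because $c_n$ is finite, this term can be absorbed on the left once $2^n\ge2D$. Only finitely many $n$ remain, so for some $M_0$ and all $n$,
$$c_n\le M_0^n+\sum_{k\ge2}D^k\sum_{n_1+\dots+n_k=n}c_{n_1}\cdots c_{n_k}.$$
By induction, $c_n$ is at most the $n$th Taylor coefficient of the solution of
$$w=\frac{M_0z}{1-M_0z}+\frac{D^2w^2}{1-Dw},\qquad w(0)=0.$$
This solution is analytic near $0$ by the implicit function theorem. ∎

**Proof of Theorem A.** Put $\delta=1/(2C_1M)$ and $X=\operatorname{supp}g$. By (15), for $\varepsilon\le\ell\le1$,
$$|g|_\ell\le\delta\quad\Longrightarrow\quad\sum_n\|S_n^\varepsilon(g)\|_{X^\ell}\le\exp\big(C\ell^{-2}\operatorname{area}(X^\ell)\big).\tag{16}$$
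By (5), every $g$ satisfies the hypothesis for small $\ell$. Applied to $2g$, the bound gives $\|S_n^\varepsilon(g)\|\le C2^{-n}$ uniformly in small $\varepsilon$.

Proposition 1 now shows that $S^\varepsilon(g)\to S(g)$ in norm, that $S$ satisfies (1) and (16), and that $S(g)$ converges to its planar version as $R\to\infty$. For $zg$, take $\ell\asymp(1+|z|)^{-1/(y-\eta)}$ in (16). The order is then at most $2/(y-\eta)$, and $\eta$ is arbitrarily small. ∎

## 6. Infinite volume

Let $\mathcal E$ be the commutative algebra spanned by symbols $[f]$, one for each coupling, with $[f][f']=[f+f']$. Isometries act on $\mathcal E$, and the orientation-reversing ones act antilinearly. When $Z_R(\lambda)>0$, define a linear functional by
$$\omega_R([f])=Z_R(\lambda+f)/Z_R(\lambda).$$

Let $\theta$ be the reflection in a great circle. Choose a symmetric grid that avoids the circle. If the $f_i$ are supported in one open hemisphere, (6) gives
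$$S^\varepsilon(\lambda+\theta f_i+f_j)=\theta F_i\cdot F_j,$$
where $F_j$ is the product over the sites in that hemisphere. Letting $\varepsilon\to0$, we find that $Z_R(\lambda)\ge0$ and that
$$\omega_R(\theta A\cdot A)\ge0$$
for $A$ supported in the hemisphere. So the Cauchy–Schwarz inequality holds across every great circle.

**Lemma 3.** *Let $s\le s'\le R/100$. Let $A$ be supported within distance $s$ of a geodesic segment of length $s'$. There are $N\asymp R^2/(ss')$ isometries $\tau_j$, under which the $2s$-neighbourhood of the segment has disjoint images, such that*
$$|\omega_R(A)|^N\le\omega_R\Big(\prod_j\tau_jA\Big).$$

**Proof.** Suppose $A$ is supported in an open lune, and $\theta$ is the reflection in one of its sides. Then $|\omega_R(A)|^2\le\omega_R(\theta A\cdot A)$, and $\theta A\cdot A$ is supported in a lune of twice the angle.

Place the $2s$-neighbourhood in a lune whose equator contains the segment and whose angle is $\pi2^{-k}\in(6s'/R,12s'/R]$. Double until the angle is $\pi/4$. This produces $\asymp R/s'$ copies along an arc of length $\pi R/4$.

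The $2s$-neighbourhood of that arc lies in a second lune, of angle $\pi2^{-k'}\in(6s/R,12s/R]$, with the arc centred on its middle meridian. Double again until the angle is $\pi/4$. ∎

Put $u=-R^{-2}\log Z_R(\lambda)$ and $u_+=\max(u,0)$. Let $f$ be supported as in Lemma 3, with $|\lambda|_\ell+|f|_\ell\le\delta$. The sum of the disjoint copies of $f$ has the same norm as $f$. Lemma 3 and (16) therefore give
$$|\omega_R([f])|\le\exp\big(Css'(\ell^{-2}+u_+)\big).\tag{17}$$

### Proof of Theorem B(a)

The upper bound is (16). For the lower bound, let $u(t)=-R^{-2}\log Z_R(t\lambda)$ on the maximal interval $[0,t_*)\subset[0,1]$ on which $Z_R(t\lambda)>0$.

Fix $\ell_0\le1$, independent of $R$, such that $|\lambda|_\ell\le\delta/2$ and $|\chi_b\lambda|_\ell\le\delta/2$ for all $\ell\le\ell_0$. Here $(\chi_b)$ is the partition of unity at scale $\ell$. At a given $t$, choose
$$\ell=\ell_0(1+u_+(t))^{-1/2}.$$
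Apply (17) with background $t\lambda$ and $s=s'=\ell$. It gives $|\omega_R([z\chi_b\lambda])|\le C$ for $|z|\le1$. By Cauchy's estimate, the derivative at $z=0$ is at most $C$.

These derivatives sum to $\frac d{dt}\log Z_R(t\lambda)$, and there are $O(R^2/\ell^2)$ of them. Thus
$$|u'(t)|\le C\ell_0^{-2}(1+u_+(t)),\qquad u(0)=0.$$
By Gronwall's inequality, $u$ is bounded uniformly in $R$. In particular $Z_R(t\lambda)$ cannot reach zero on $[0,1]$. ∎

### Proof of Theorem B(b)

*The limit.* By (a) and (17), the entire functions $f\mapsto\omega_R([f])$ are uniformly bounded, for large $R$, on $C^2$-bounded sets of couplings supported in a fixed disc. By Cauchy's estimate they are equicontinuous there. A diagonal argument gives a subsequential limit $\omega$.

Every planar isometry is a locally smooth limit of isometries of $\Sigma_R$, and the real axis is a great circle for every $R$. Hence $\omega$ is Euclidean covariant and reflection positive. For $f$ supported within distance $s$ of a segment of length $s'\ge s$,
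$$|f|_{\ell_0}\le\delta/4\quad\Longrightarrow\quad|\omega([f])|\le e^{Css'}.\tag{18}$$
Constants may now depend on $\lambda$.

It remains to prove (2). Let $\theta$ be the reflection in the real axis. Let $\mathcal H$ be the Hilbert space obtained from the elements supported in the open upper half-plane, with $(A,A')=\omega(\theta A\cdot A')$. Let $T_t$ be translation upwards by $t$. For a symmetric operator $H$ on this domain, iterating Cauchy–Schwarz gives
$$(A,HA)\le\|A\|^{2-2/m}(A,H^mA)^{1/m},\qquad m=2^k.\tag{19}$$

*Step 1: translations are contractions.* On $\Sigma_R$, let $\rho_t$ be the rotation that moves the imaginary axis by arclength $t$. For large $R$, the element $A$ is supported in the lune between the real axis and its image under $\rho_b$, with $b$ independent of $R$.

Put $k(t)=\omega_R(\theta A\cdot\rho_tA)$. Reflection positivity gives $k(2t)\ge0$ and $k(t+t')^2\le k(2t)k(2t')$ for $t,t'\in[0,\pi R-b]$. So $k$ is convex on $[0,2\pi R-2b]$. Both endpoint values are bounded uniformly in $R$, because $\rho_{2\pi R-2b}=\rho_{-2b}$. In the limit,
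$$\sup_{t\ge0}\,(A,T_tA)<\infty.\tag{20}$$
By (19), $\|T_t\|\le1$.

*Step 2: elements supported in the quadrant $\{\operatorname{Re}z>\ell_0,\ \operatorname{Im}z>0\}$ are dense.* Widder's theorem [Wi] says that a continuous function $k$ for which $k(t+t')$ is a positive semidefinite kernel on an open interval is the two-sided Laplace transform of a positive measure. It follows that a continuous curve $\xi(t)$ in $\mathcal H$ is real analytic whenever $(\xi(t),\xi(t'))$ depends only on $t+t'$. This applies to vertical translations and to rotations about $0$.

Let $\Psi$ be orthogonal to the quadrant. For large $t$, the support of $T_tA$ lies in a narrow vertical cone. Its rotations by angles in $(-\pi/3,\pi/3)$ stay in the upper half-plane, and an open set of them lies in the quadrant. By analyticity in the angle, $\Psi\perp T_tA$. By analyticity in $t$, this holds for all $t>0$. Letting $t\to0$ gives $\Psi\perp A$, so $\Psi=0$.

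*Step 3: small sources give bounded operators.* Let $f$ be supported in $(-\ell_0,\ell_0)\times(0,h)$, with $h\le\ell_0$ and $|f|_{\ell_0}\le\delta/4$. Define $\hat fA=[f]\,T_hA$. Its formal adjoint has the same form, with $f$ replaced by $T_h\theta f$.

Put $H=\hat f^\dagger\hat f$. Then
$$(A,H^mA)=\omega\big([f_m]\cdot\theta A\cdot T_{2mh}A\big),$$
where $f_m$ is a column of $2m$ disjoint copies of $f$.

Let $A$ be supported in the quadrant, and let $\theta'$ be the reflection in $\operatorname{Re}z=\ell_0$. Put $A'=A\cdot\theta'A$. Cauchy–Schwarz across this line, followed by (18) and (20), gives
$$(A,H^mA)^2\le\omega([f_m+\theta'f_m])\,(A',T_{2mh}A')\le C_Ae^{Cm}.$$
By (19), $\|\hat fA\|\le C\|A\|$, with $C$ independent of $A$, $f$ and $h$. Since $\hat f$ is closable, Step 2 extends this bound to all $A$. By translation invariance it also holds for horizontally shifted rectangles.

*Step 4: the bound (2).* First let each $f_i$ be supported in a ball $B(x_i,\rho)$, with $\rho=\ell_0/(4n^3)$. There is a direction in which every $x_i-x_j$ has a projection of length at least $|x_i-x_j|/n^2$. Indeed, each pair excludes at most a fraction $n^{-2}$ of the directions. Rotate this direction to the vertical.

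Project the balls to the vertical axis. Each connected component of the union has length at most $2n\rho$, so the corresponding centres are within $\ell_0/2$ of each other. Each group of balls therefore lies in a rectangle as in Step 3, and these rectangles lie in disjoint horizontal strips.

Suppose $|z_i||f_i|_{\ell_0}\le\delta/(4n)$. Then $\omega([\sum z_if_i])$ is the expectation, in the vector $1$, of a product of translations and at most $n$ operators from Step 3. It is bounded by $C^n$. Cauchy's estimate gives
$$|W_n(f_1,\dots,f_n)|\le(Cn)^n\prod|f_i|_{\ell_0}.$$
A general $f_i$ splits into $O(n^6)$ such pieces per unit area, and the cutoffs increase $C^2$ norms by a factor $O(n^6)$. This proves (2).

The bound (2) is condition E0″ of Osterwalder and Schrader [OS]. Their theorem states that this condition, together with symmetry, Euclidean invariance and reflection positivity, yields Wightman distributions satisfying all the axioms other than clustering. ∎

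## 7. Short distances

Let $\bar y=\min\{y_a:\lambda^a\ne0\}$, with $\bar y=y$ if $\lambda=0$. Write $\mathsf O(f)=\partial_z[zf]|_{z=0}$. Lemma 3 extends to polynomials in these derivatives by taking limits of difference quotients.

Let $A$ be a fixed linear combination of products of at most $p$ factors $\mathsf O(f_i)$, where the $f_i$ in each product have disjoint supports in $\mathbb D$. We allow a bounded constant term depending on $t$. Let $A_t$ be obtained by replacing each $f$ by $f_t$. Let $A_t\{g\}$ be the observable obtained by replacing $[f]$ by $S(g+f)$.

For small $\zeta>0$ put
$$K=t^{-\zeta},\qquad s=Kt,\qquad\mu=s^{\bar y-\eta},\qquad\Gamma=(K^4t^{-\eta})^p,\qquad\chi_s(x)=\chi(|x|/s).$$
By (5), $|f_t|_{s/10}\le CK^4t^{-\eta}$. Write $B_r=B(0,r)$.

**Lemma 4.** *For small $t$, with planar observables on the right,*
$$|\omega(A_t)|\le C\Big(\|A_t\{\lambda\chi_s\}\|_{B_{3s}}+\mu\|A_t\{0\}\|_{B_{s/2}}+\mu^2\Gamma\Big).$$

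**Proof.** Apply Lemma 3 with both lengths equal to $10s$. We get $N\asymp R^2/s^2$ copies, and $Z_R(\lambda)^{-1}\le C^N$ by Theorem B(a). Define
$$g_{z,w}=\lambda\Big(1-\sum_j\tau_j\chi_{4s}+\sum_jz_j\,\tau_j\chi_s+\sum_jw_j\,\tau_j(\chi_{4s}-\chi_s)\Big),$$
$$\Psi(z,w)=\Big\langle\Big(\prod_j\tau_jA_t\Big)\{g_{z,w}\}\Big\rangle.$$
Then $|\omega_R(A_t)|^N\le C^N|\Psi(1,1)|$.

In each pair $(z_j,w_j)$, write evaluation at $(1,1)$ as the sum of three operations:

1. evaluation at $(1,0)$;
2. the difference between $w_j=1$ and $w_j=0$, taken at $z_j=0$;
3. the mixed difference in both variables.

In case 1, the factor $\tau_j(A_t\{\lambda\chi_s\})$ splits off by (1), and everything else is supported outside $\tau_jB_{4s}$. In case 2, the factor $\tau_j(A_t\{0\})$ splits off, and everything else is supported outside $\tau_jB_s$.

Let $k$ indices be in case 3. The remaining observable is holomorphic in the remaining variables. Use (16) at scale $s/10$ and Cauchy's estimate in the sources. On the polydisc of radius $c/\mu$, its norm is at most $C^N\Gamma^k$. Each difference therefore gains a factor $C\mu$.

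By (N2), the sum of all $3^N$ terms is at most $C^N$ times the $N$th power of the bracket in the lemma, computed on $\Sigma_R$. Take $N$th roots and let $R\to\infty$. ∎

The same Cauchy estimates give, in $\mathcal A(B_{3s})$,
$$A_t\{\lambda\chi_s\}=A_t\{0\}+\partial_zA_t\{z\lambda\chi_s\}|_{z=0}+O(\mu^2\Gamma).\tag{21}$$
The component $\lambda^a$ contributes $O(s^{y_a-\eta}\Gamma)$ to the linear term.

### Proof of Theorem B(c)

After rescaling, we may assume that the $f_i$ are supported in $\mathbb D$. Take $A=\prod\mathsf O(f_i)-\langle\prod E_1(f_i)\rangle$. By dilation invariance and (4),
$$\|A_t\{0\}\|_{B_{s/2}}=\|A\{0\}\|_{B_{K/2}}\to0 .$$
Choose $\eta$ and $\zeta$ so small that $\mu\Gamma\to0$. Lemma 4 and (21) give $\omega(A_t)\to0$. ∎

### Proof of Theorem B(d)

All test functions now multiply the field $O$, of dimension $\Delta=2-\bar y$. Let $\mathcal D$ be the span of the products $f_1\otimes f_2\otimes f_3$ with disjoint supports in $\mathbb D$.

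Let $\mathcal Q$ be the space of rotation-covariant maps
$$f\mapsto\int\big(fQ+\partial_\nu f\,Q^\nu\big),$$
where $Q$ has dimensions less than $\Delta$ and the $Q^\nu$ have dimensions less than $\Delta-1$. This space is finite-dimensional and includes the case $Q=\Omega$. For $G\in\mathcal D$, a *modification* of $E_3(G)$ is obtained by replacing at least one of its three factors $f\mapsto\int fO$ by an element of $\mathcal Q$.

Choose $\eta$ and $\zeta$ so small that $\mu^2\Gamma$, and $s^{y_a-\eta}\Gamma$ for every $y_a>\bar y$, are $o(t^{\bar y})$. Fix $M>2/\zeta$ and a large constant $K_0$. Define
$$b(G)=\langle E_4(G\otimes\chi_{K_0})\rangle+\int(1-\chi_{K_0}(z))\,\big\langle O(z)\,(1-P_0^M)E_3(G)\big\rangle\,d^2z.$$
By (4), the integrand is $O(|z|^{-M})\|E_3(G)\|_{\mathbb D}$.

**Lemma 5.** *There is $G\in\mathcal D$ such that $b(G)=1$, $P_0^ME_3(G)=0$, and every modification of $E_3(G)$ has expectation zero.*

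**Proof.** The proof uses Zamolodchikov's observation [Z1] that $\bar\partial T$ is proportional to $(2-\Delta)\partial O$ at first order.

The vanishing conditions are given by finitely many linear functionals. If the lemma failed, $b$ would be a linear combination of them. All these functionals extend continuously to test functions on $\mathbb D^3$ supported at non-coincident points, and $\mathcal D$ is dense there. So it suffices to find $G_\rho$ on which the constraint functionals tend to zero while $b$ does not.

We use three standard consequences of unitarity and the Virasoro Ward identities.

* Fields of spin $2$ have dimension at least $2$.
* A field $v$ of spin $2$ and dimension $2$ is holomorphic, and
$$\langle v(x)O(z)O(w)\rangle=c(v)\frac{(z-w)^2|z-w|^{-2\Delta}}{(x-z)^2(x-w)^2}.$$
Derivatives of currents give zero, by symmetry in $z$ and $w$.
* The stress tensor has $c(T)\ne0$.

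By the first fact and (4), we have the following.

($\ast$) An observable of spin $2$ about $x$, with norm $m$ on $B(x,r)$, has norm $O(mr^2)$ on any fixed ball about $x$.

Choose $\psi(x_1,x_2)$ supported in $\mathbb D^2$ away from the diagonal, with
$$\psi(e^{i\alpha}x_1,e^{i\alpha}x_2)=e^{-2i\alpha}\psi(x_1,x_2),\qquad\int\psi\,(x_1-x_2)^2|x_1-x_2|^{-2\Delta}=1.$$
Then $E_2(\psi)$ has spin $2$. Let $T'$ be its component of dimension $2$. The normalization of $\psi$ gives $(v,T')=c(v^*)=\overline{c(v)}$. Hence $T'\ne0$ and $c(T')=\|T'\|^2>0$.

Put $\psi_{\rho,x}(x_1,x_2)=\rho^{2\Delta-6}\psi\big(\frac{x_1-x}\rho,\frac{x_2-x}\rho\big)$. By (4), $E_2(\psi_{\rho,x})\to T'(x)$ in norm on any ball about $x$. Its norm on $B(x,r)$ is $O(r^{-2})$ for $r\ge L_0\rho$.

For $h$ and $f$ with disjoint supports in $\mathbb D$, set
$$G_\rho=\int\bar\partial h(x)\,\psi_{\rho,x}\otimes f\ d^2x.$$
Since $T'$ is holomorphic, $\int\bar\partial h(x)E_2(\psi_{\rho,x})\,d^2x\to0$ in norm. Hence $E_3(G_\rho)\to0$, and the same holds if only the third factor is modified. If one of the first two factors is modified, the observable at $x$ has spin $2$ and norm $o(\rho^{-2})$ on $B(x,2\rho)$. It tends to zero by ($\ast$). So all the constraint functionals tend to zero.

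Let $\chi'$ equal $1$ near $\operatorname{supp}h$ and have support disjoint from that of $f$. By factorization and the preceding paragraph,
$$b(G_\rho)=\int\bar\partial h(x)\,\big\langle E_3(\psi_{\rho,x}\otimes\chi')\,E_1(f)\big\rangle\,d^2x+o(1).$$
Split $\chi'$ into a radial bump about $x$ of radius comparable to $L_0\rho$, radial dyadic shells, and an outer part vanishing near $x$.

By (8) and a Fourier expansion of $\psi$, the bump gives an observable of spin $2$ with norm $O(\rho^{-2+\bar y-3\eta})$ at scale $\rho$. Its contribution tends to zero by ($\ast$). By factorization, the shell of radius $r$ gives an observable of spin $2$ with norm $O(r^{-2+\bar y})$ at scale $r$. It contributes $O(r^{\bar y})$, uniformly in $\rho$.

By dominated convergence, along dyadic $\rho$,
$$b(G_\rho)\to\int\bar\partial h(x)\ \mathrm{p.v.}\!\int\chi'(z)\,\langle T'(x)O(z)E_1(f)\rangle\,d^2z\,d^2x.$$
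Since $\bar\partial\,\mathrm{p.v.}\,x^{-2}=-\pi\partial\delta_0$, this limit equals
$$\pi(2-\Delta)\,c(T')\iint\frac{h(x)f(w)}{(x-w)|x-w|^{2\Delta}}\,d^2x\,d^2w.$$
It is nonzero for suitable $h$ and $f$. ∎

Take $G$ from Lemma 5, and let $t\to0$ through powers of two. By (14), dilating by $1/t$ changes $E_2$ only by adding the counterterms with $1<r\le1/t$. On $f\otimes\chi_K$, these define an element of $\mathcal Q$, because $\sigma=\Delta-\bar y<\Delta$. Each scale contributes coefficients of size $r^{\Delta_e+k-\sigma}\le1$, so this element has size $O(\log(1/t))$.

By factorization, the dilate of $E_4(G_t\otimes\chi_s)$ is therefore
$$t^{\bar y}\big(E_4(G\otimes\chi_K)+D_t\big),$$
where $D_t$ is a sum of modifications of $E_3(G)$ of size $O(\log(1/t))$. Since $\langle D_t\rangle=0$, (4) gives $\|D_t\|_{B_{3K}}\to0$.

For fixed $K_1\ge K_0$, the observable $E_4(G\otimes(\chi_K-\chi_{K_1}))$ has norm $O(K_1^{2-M})$ on $B_{3K}$. On the same ball, $E_4(G\otimes\chi_{K_1})$ differs from its expectation by $o(1)$ as $K\to\infty$. That expectation tends to $b(G)=1$ as $K_1\to\infty$. Thus
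$$\|E_4(G_t\otimes\chi_s)-t^{\bar y}\|_{B_{3s}}=o(t^{\bar y}).$$
Also $\|E_3(G_t)\|_{B_{s/2}}=O(K^{-M})=o(t^{\bar y})$.

Apply Lemma 4 and (21) to the cubic polynomial defined by $G$, minus the constant $t^{\bar y}$. We obtain
$$W_3(G_t)=t^{\bar y}(1+o(1)).$$
By Lemma 5, the three-point function of $O+c$ in the CFT vanishes on every $G_t$. This proves (d). ∎

## 8. Proof of stability

### 8.1 Free bosons

A lattice theory has $V=\bigoplus_{(p,\bar p)}\mathcal F_p\otimes\overline{\mathcal F}_{\bar p}$. Here the $\mathcal F_p$ are Fock spaces, and $(p,\bar p)$ runs over a discrete subgroup of $\mathbb R^d\oplus\mathbb R^d$ on which $|p|^2-|\bar p|^2$ is an even integer. Correlators vanish unless the total charge is zero. Otherwise they are, up to a phase, products of one factor for each chiral boson. Axioms (A1)–(A3) are standard consequences of Wick's theorem; see [Ga, AMT].

Consider one chiral boson, with coherent vectors $\exp\big(\sum_m\alpha_{i,m}a_{-m}/\sqrt m\big)|p_i\rangle$ involving finitely many modes. Define real measures on the unit circle by
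$$d\mu_i=\Big(p_i+2\operatorname{Re}\sum_m\sqrt m\,\alpha_{i,m}e^{-im\vartheta}\Big)\frac{d\vartheta}{2\pi}.$$
By continuity and Möbius invariance, we may assume that the closed discs are disjoint and bounded. Wick's theorem gives the chiral factor as
$$F=\exp\Big(\sum_{i<j}\iint\log(\gamma_iz-\gamma_jw)\,d\mu_i\,d\mu_j+\frac12\sum_i\iint\log\frac{\gamma_iz-\gamma_iw}{z-w}\,d\mu_i\,d\mu_i\Big).$$

Let $I(\mu)=-\iint\log|z-w|\,d\mu\,d\mu$. Then $I(\mu_i)=|\alpha_i|^2$, and $I\ge0$ on measures of total mass zero. Hence
$$\log|F|=-\tfrac12I\Big(\sum_i\gamma_{i*}\mu_i\Big)+\tfrac12\sum_iI(\mu_i)\le\tfrac12\sum_i|\alpha_i|^2.$$

Apply Cauchy's estimate with radius $\sqrt n$ in a mode of occupation number $n$. For normalized occupation vectors this costs $\sqrt{n!}\,(e/n)^{n/2}\le e^{n/2}$. So (S) holds for these basis vectors with $\kappa=e^{1/2}$. Since $\dim V_\Delta\le C^\Delta$, it holds for all vectors with a larger $\kappa$. ∎

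### 8.2 Segal theories

A *compact unitary Segal CFT* [Se, Ga] has a Hilbert space $H$, the completion of $V$, with $V_0=\mathbb C\Omega$. It assigns an amplitude $\mathcal Z(M)$ to each compact oriented Riemannian surface whose parametrized boundary circles have flat cylindrical collars of circumference $2\pi$. We use the following axioms.

* $\mathcal Z(M)$ lies in the Hilbert tensor product of one copy of $H$ per boundary circle. Gluing is contraction, and reversing orientation is complex conjugation. Thus $\|\mathcal Z(M)\|^2=\mathcal Z(DM)$, where $DM$ is the double.
* Multiplying the metric by $e^{2u}$, with $u=0$ near the boundary, multiplies $\mathcal Z$ by $\exp\big(\frac c{24\pi}\int(|\nabla u|^2+2\mathsf Ku)\big)$. Here $\mathsf K$ is the curvature.
* For closed $M$, the amplitude is continuous in the metric, in the $C^\infty$ topology.
* Flat cylinders give the semigroup that defines the grading. A rotationally symmetric cap gives a nonzero multiple of $\Omega$.

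The correlator $\langle\prod v_i[\gamma_i]\rangle$ is the amplitude of the complement of the discs, evaluated on $\bigotimes v_i$ and divided by its value on $\bigotimes\Omega$. Axioms (A1)–(A3) are the genus-zero part of this structure.

Replacing a chart by one with a larger disc acts on fields by a contraction of $H$. Indeed, automorphisms of $\mathbb D$ act unitarily, a dilation by $r<1$ acts by $r^\Delta$, and every Möbius map of $\overline{\mathbb D}$ into $\mathbb D$ is a product of such maps.

Call charts $\gamma_1,\dots,\gamma_n$ *admissible* if no disc contains the centre of another chart. For a small absolute constant $q$, fixed in Step 3, put
$$\mathcal N^2=\sum_{e_1,\dots,e_n}q^{2\sum\Delta_{e_i}}\Big|\Big\langle\prod e_i[\gamma_i]\Big\rangle\Big|^2.$$
We prove by induction that
$$\mathcal N\le C^{n-2}\quad\text{for admissible charts and }n\ge3.\tag{22}$$
This implies (S). Omit all factors $\Omega$, and absorb $C^n$ into $\kappa^{\sum\Delta_i}$ using the gap above dimension zero. For $n\le2$, (S) follows from (A3) and the contraction property.

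*Step 1: splitting along a wide annulus.* Suppose there is a chart $\gamma$ such that $\gamma(0)$ and $\gamma(\infty)$ are centres, the annulus $\gamma\{1\le|z|\le q^{-2}\}$ contains no centre, and each side of it contains at least two centres.

Apply (A3), and use $e[\gamma]=q^{2\Delta_e}e[\gamma\circ q^{-2}]$. This produces two configurations, of sizes $k+1$ and $n-k+1$. They are admissible, because each new centre is a centre of the group it replaces. Cauchy–Schwarz and induction give
$$\mathcal N\le\mathcal N'\mathcal N''\le C^{k-1}C^{n-k-1}=C^{n-2}.$$

It remains to prove $\mathcal N\le C_0^n$ when there is no such annulus, with $C_0$ independent of $C$. Then (22) holds with $C=C_0^3$.

*Step 2: counting scales.* By Möbius invariance, assume that three centres are equally spaced on the equator of the unit sphere. Let $h(x)$ be the distance from $x$ to its second nearest centre. This function is positive and 1-Lipschitz. We claim that
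$$\int h^{-2}=O(n).\tag{23}$$

There is $L=L(q)$ with the following property. If $x$ is a centre, $r\le1/L$, and $B(x,r)$ contains two centres, then $B(x,Lr)\setminus B(x,r)$ contains a centre. To see this, note that two of the three normalized centres have distance at least $\pi/3$ from $x$. A chart sending $0$ to $x$ and $\infty$ to one of them has bounded distortion near $x$. A failure of the property would thus give an annulus as in Step 1.

Choose nested maximal $2^{-j}$-separated sets $P_j$ of centres, and fix $m$ with $2^m>5L$. Let $r=2^{-j}\le1/(4L)$. If $h(x)\le r$, then $x$ is within $2r$ of some $p\in P_j$, and $B(p,4r)$ contains two centres. By the property above, another point of $P_j$ lies within $5Lr$ of $p$. These two points cannot both belong to $P_{j-m}$. Therefore
$$\operatorname{area}\{h\le r\}=O\big(r^2(|P_j|-|P_{j-m}|)\big).$$
Dividing by $r^2$ and summing over $j$ proves (23).

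*Step 3: a triangulation.* We use a graded Delaunay triangulation, as in mesh generation [Ru]. Put $a=1/100$. Extend the centres to a maximal set $Q$ satisfying
$$d(v,v')\ge a\min(h(v),h(v'))\qquad\text{for distinct }v,v'\in Q.$$
Every point $x$ is then within $ah(x)$ of $Q$. So a spherical Delaunay triangle with circumcentre $x$ has circumradius at most $ah(x)$ and edges of length at least $ah(x)/2$. The triangles are uniformly nondegenerate and have size comparable to $h$. By (23) there are $O(n)$ of them.

Remove the discs $B(v,a'h(v))$ for $v\in Q$, and call the remaining surface $M$. Here $a'$ is an absolute constant, so small that each doubled disc avoids the other doubled discs and all edges not ending at $v$.

For small $q$ we have $\gamma_i(q\mathbb D)\subset B(x_i,a'h(x_i)/2)$, where $x_i=\gamma_i(0)$. Indeed, $\gamma_i(\mathbb D)$ omits the nearest other centre $x_j$. It also omits a normalized centre at distance at least $\pi/3$ from both $x_i$ and $x_j$. In stereographic projection from that point, $\gamma_i(\mathbb D)$ is a disc or half-plane omitting $x_j$. Hence
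$$|\gamma_i(z)-x_i|\le\frac{2|z|}{1-|z|}\,|x_i-x_j|.$$
This fixes $q$ as an absolute constant.

Insert $\Omega$ at the added vertices. The contraction property gives
$$\mathcal N\le\frac{\|\mathcal Z(M)\|}{|(\mathcal Z(M),\Omega^{\otimes Q})|}.\tag{24}$$

*Step 4: cutting the double into pairs of pants.* Multiply the round metric by $e^{2u}$, where $u+\log h=O(1)$ and $\nabla^ku=O(h^{-k})$ for $k\ge1$. Arrange that each removed disc, together with a collar, becomes one fixed rotationally symmetric cap with a cylindrical end. A partition of unity gives such a $u$.

Each cap contributes the same nonzero multiple of $\Omega$. By (23), the exponent in the Weyl formula is $O(n)$. So the denominator in (24) is at least $e^{-O(n)}$.

The square of the numerator is $\mathcal Z(DM)$. The edges of the triangulation meet the boundary circles orthogonally. They therefore double to disjoint closed curves, which cut $DM$ into one pair of pants for each triangle.

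A neighbourhood of such a curve is the quotient of a lens by the product of the inversions in the two boundary circles. It is thus conformally a flat cylinder, with modulus bounded below. A further Weyl transformation, with uniformly bounded derivatives, gives every curve a flat collar of circumference $2\pi$. This changes $\mathcal Z(DM)$ by a factor $e^{O(n)}$.

The resulting pairs of pants form a precompact family of smooth Riemannian surfaces. The squared norms of their amplitudes are genus-two partition functions, so these norms are uniformly bounded by continuity.

Every cut separates two different pairs of pants. Contracting two Hilbert tensors over all their common indices gives a tensor whose norm is at most the product of their norms. Hence
$$\mathcal Z(DM)\le e^{O(n)}\prod_{\text{pants }P}\|\mathcal Z(P)\|\le e^{O(n)}.$$
With (24), this gives $\mathcal N\le C_0^n$ and completes the proof of Theorem C. ∎
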